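\documentclass[11pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mcg}{\mathcal{M}}
\newcommand{\hMcg}{\widehat{\mathcal{M}}}
\newcommand{\Torelli}{\mathcal{I}}
\newcommand{\hpi}{\widehat{\pi}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title[]{Congruence subgroups and the Johnson filtration\\ after adding one handle}
\author{Claude}
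\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Sigma$ be a compact oriented surface with connected boundary. For any finite quotient $F$ of its mapping class group, we find a congruence subgroup all of whose reducible elements are sent to the center of $F$. Moreover, the congruence kernel consists exactly of the profinite mapping classes that become central when one handle is added to $\Sigma$. The same method shows, integrally and in all degrees, that the Johnson filtration and the lower central series of the Torelli group become cofinal up to the center. We give applications to quantum representations and to surgery equivalence relations for $3$-manifolds.
\end{abstract}

\maketitle

\begin{center}
\textsc{Introduction}
\end{center}

\vspace{0.2cm}

Throughout this paper, $\Sigma$ is a compact connected oriented surface of genus $g\geq 1$ whose boundary is a single circle. We denote by $\Mcg$ its mapping class group, by $\Torelli\subset \Mcg$ its Torelli group, and by $\pi$ its fundamental group based at a point $\star\in\partial\Sigma$. A standard way to approximate $\Mcg$ is to let it act on quotients of $\pi$. For a normal subgroup $N$ of $\pi$, set
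$$
\Mcg_N := \big\{ f\in \Mcg \ \big\vert\ f(u)u^{-1}\in N \hbox{ for all } u\in\pi \big\}.
$$
A subgroup of $\Mcg$ that contains $\Mcg_N$ for some $N$ of finite index is called a \emph{congruence subgroup}. The terms $N=\Gamma_{k+1}\pi$ of the lower central series give instead the \emph{Johnson filtration} $\Mcg[k]$, on which the Johnson and Morita homomorphisms are defined \cite{Morita_abelian}. In the Ptolemy groupoid, dividing by $\Mcg[k]$ amounts to remembering the colors of the edges of a fatgraph only modulo $N$ \cite{MP,Massuyeau}. One would like to know how much of $\Mcg$ is lost in these approximations. This question takes two classical forms.

The first one is the \emph{congruence subgroup problem} \cite{Ivanov_problems}: is every finite-index subgroup of $\Mcg$ a congruence subgroup? Equivalently, denoting profinite completions by hats, is the \emph{congruence kernel}
$$
C := \Ker\big(\hMcg \longrightarrow \Aut(\hpi)\big)
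$$
trivial? The answer is positive in genus $0$, $1$ and $2$, by works of Diaz, Donagi and Harbater \cite{DDH}, Asada \cite{Asada} and Boggi \cite{Boggi_hyperelliptic}. To our knowledge, it is unknown in any higher genus. Boggi related the general case to the topology of a completed curve complex, through an induction that assumes the answer for subsurfaces \cite{Boggi_procongruence}. Wilton deduced a positive answer from the hypothesis that all hyperbolic groups are residually finite \cite{Wilton}.

The second form asks whether the Johnson filtration sees all the nilpotent quotients of $\Torelli$; see \cite{Morita_survey}. One has $\Gamma_k\Torelli\subset\Mcg[k]$, but Hain proved that the two filtrations are not cofinal \cite{Hain}. His obstruction is central, and it is detected by Morita's core of the Casson invariant. Kupers and Randal-Williams showed that all obstructions are central, provided that one uses rational coefficients and that the genus is large with respect to the degree \cite{KRW}. Under the same two provisos, Naef and Willwacher then obtained injectivity of the Johnson homomorphisms in higher degrees \cite{NW}. These proofs rely on high-dimensional manifolds and graph complexes.\\

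In this paper, we answer both questions up to the center, at the cost of a single handle. Let $\Sigma^+$ be obtained from $\Sigma$ by adding one handle, and let $\Mcg^+$ and $\Torelli^+$ be the corresponding groups. We prove the following in every genus (Theorem~\ref{th:kernel}).

\begin{quote}
\emph{An element of $\hMcg$ belongs to the congruence kernel if, and only if, its image in $\hMcg^+$ is central.}
\end{quote}

\noindent
This has a consequence that involves only the surface $\Sigma$, for $g\geq 2$ (Theorem~\ref{th:reducible}).

\begin{quote}
\emph{For any finite quotient $F$ of $\Mcg$, there is a congruence subgroup all of whose reducible elements are sent to the center of $F$.}
\end{quote}

\noindent
Thus, modulo the center, the congruence subgroup problem has a positive answer on the stabilizer of every curve, with no assumption on lower genera. On the nilpotent side, we obtain the following for all $g\geq 2$ and $k\geq 1$ (Theorem~\ref{th:Johnson}).

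\begin{quote}
\emph{The image of $\Mcg[20k]$ in $\Mcg^+/\Gamma_k\Torelli^+$ is central. Conversely, an element of $\Mcg$ whose image is central belongs to $\Mcg[k]$.}
\end{quote}

\noindent
This statement is integral, and it needs no relation between $g$ and $k$. When $g$ is large with respect to $k$, the additional handle can be removed (Corollary~\ref{cor:stable}).

As by-products, we show that the finite quotients of $\Mcg$ given by the $\SO(3)$ quantum representations are congruence quotients. We also show that twisting a $3$-manifold by an element of $\Mcg[20k]$ amounts, up to $Y_k$-equivalence, to a connected sum with a homology sphere.

The proofs are elementary. Pushing one foot of the new handle around $\Sigma$ gives a copy of $\pi$ inside $\Mcg^+$. We observe that this copy, together with two Dehn twists in the handle, generates the whole of $\Mcg^+$. Hence any quotient of $\Mcg^+$ determines a quotient of $\pi$ which controls the conjugation action of $\Mcg$. This follows the pattern of the classical centrality arguments for arithmetic groups, where the congruence kernel is shown to commute with a generating family of unipotent subgroups; see \cite{PR}. Pushing subgroups have served related purposes before. They appear in Asada's work \cite{Asada}, in the study of quantum representations by Koberda and Santharoubane \cite{KS}, and, with a shift of the genus by one, in the work of Putman and Wieland on abelian quotients of finite-index subgroups \cite{PW}.

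We do not solve the congruence subgroup problem itself. We do not know whether the additional handle can be dispensed with, nor whether the central image of $C$ in $\hMcg^+$ is trivial. For the Johnson filtration, the center is really needed.\\

The contents of the paper are as follows.

\tableofcontents

\section{A short review of pushing maps}

In this section, we fix our notation and collect standard facts, for which we refer to \cite[Chapter 4]{FM}. The mapping class group $\Mcg(S)$ of a compact connected oriented surface $S$ is taken relative to the boundary. Mapping classes of a subsurface are extended by the identity. A \emph{curve} is a simple closed curve, and $T_c$ denotes the Dehn twist along a curve $c$.

\subsection{The Birman exact sequence}
\label{subsec:Birman}

Let $S$ have a base point $\star\in\partial S$. Let $S^\circ$ be the boundary connected sum of $S$ with an annulus, performed next to $\star$, and let $c$ be the boundary component of the annulus that is not involved in the sum. Then $\pi_1(S^\circ)=\pi_1(S)*\langle c\rangle$, and $\Mcg(S)$ fixes the generator $c$. Capping $c$ with a disk gives back $S$, and it induces the exact sequence
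$$
1\longrightarrow \pi_1(\mathrm{U}S)\longrightarrow \Mcg(S^\circ)\longrightarrow \Mcg(S)\longrightarrow 1,
$$
which is split by the inclusion $S\subset S^\circ$. Here $\mathrm{U}S$ is the unit tangent bundle. Its fundamental group is a central extension of the free group $\pi_1(S)$ by the infinite cyclic group generated by $T_c$. We \emph{choose} a splitting of that central extension, and we obtain a homomorphism
$$
p:\pi_1(S)\longrightarrow \Mcg(S^\circ).
$$
The element $p(u)$ pushes the hole $c$ around the loop $u$. We will use the following properties.
\begin{itemize}
\item[(P1)] The twist $T_c$ is central. The kernel of the capping map is $p(\pi_1(S))\cdot\langle T_c\rangle$, and every element of $\Mcg(S^\circ)$ has the form $p(u)\,T_c^m f$ with $f\in\Mcg(S)$.
\item[(P2)] For all $f\in\Mcg(S)$ and $u\in\pi_1(S)$, there is an $m\in\Z$ such that
$$
f\,p(u)\,f^{-1}=p(f(u))\,T_c^m .
$$
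\item[(P3)] The element $p(u)$ acts trivially on $\pi_1(S^\circ)/\langle\!\langle c\rangle\!\rangle=\pi_1(S)$. It sends $c$ to $w^{-1}cw$, for some $w\in\pi_1(S^\circ)$ whose image in $\pi_1(S)$ is $u$.
\end{itemize}

\subsection{Adding one handle}

Let $\Sigma^+$ be the boundary connected sum of $\Sigma$ with a one-holed torus, performed next to $\star$. Its fundamental group $\pi^+$ is the free product of $\pi$ with the fundamental group of the torus, and $\Mcg$ acts trivially on the second factor.

In the torus, we fix two curves $a$ and $b$ which meet transversely in one point. We also fix an arc from $\Sigma$ to $a$ which meets $a\cup b$ only at its endpoint on $a\setminus b$. Thickening this arc and one side of $a$, we get an embedding
$$
\Sigma\subset\Sigma^\circ\subset\Sigma^+
$$
for which the hole of $\Sigma^\circ$ is the curve $a$. From now on, $p$ is regarded as a homomorphism
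$$
p:\pi\longrightarrow\Mcg^+ .
$$

\begin{lemma}
\label{lem:Humphries}
The group $\Mcg^+$ is generated by $T_b$ and the image of $\Mcg(\Sigma^\circ)$.
\end{lemma}

\begin{proof}
By Humphries' theorem \cite[\S 4.4]{FM}, $\Mcg^+$ is generated by the twists along a chain of curves $c_1,\dots,c_{2g+2}$ and along one more curve $c_0$. The latter meets only $c_4$, and it cobounds a pair of pants with $c_1$ and $c_3$. A regular neighborhood of $c_0\cup c_3\cup\cdots\cup c_{2g+2}$ has genus $g$ and two boundary components, one of which is parallel to $c_1$. The curve $c_2$ crosses this neighborhood along a single arc, which joins the two boundary components. By the change of coordinates principle, we can assume that the neighborhood is $\Sigma^\circ$, that $c_1=a$ and that $c_2=b$.
\end{proof}

Set $H:=H_1(\Sigma;\Z)$ and $H^+:=H_1(\Sigma^+;\Z)=H\oplus\Z a\oplus\Z b$. The orthogonal of $a$ for the intersection form is $a^\perp=H\oplus \Z a=H_1(\Sigma^\circ;\Z)$.

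\begin{lemma}
\label{lem:flag}
The group $p(\pi)$ preserves the flag $0\subset\Z a\subset a^\perp\subset H^+$, and it acts trivially on the three successive quotients. In particular, $p(\Gamma_3\pi)\subset\Torelli^+$.
\end{lemma}

\begin{proof}
The element $p(u)$ fixes the class $a$. So it preserves $a^\perp$ and it acts trivially on $H^+/a^\perp$. It acts trivially on $a^\perp/\Z a$ by (P3). Finally, a group of unitriangular matrices with three diagonal blocks is nilpotent of class at most $2$.
\end{proof}

\section{From quotients of $\Mcg^+$ to quotients of $\pi$}

In this section, we associate to any quotient of $\Mcg^+$ a quotient of $\pi$ which determines the image of $\Mcg$ up to the center. Finite and nilpotent quotients are treated in the next two sections.

\subsection{Construction}

Our starting point is that the Dehn twists of $\Sigma$ can be recovered from pushing maps.

\begin{lemma}
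\label{lem:formula}
For any curve $\gamma$ in the interior of $\Sigma$, there is an $x\in p(\pi)\cdot\langle T_a\rangle$ such that
\begin{equation}
\label{eq:formula}
T_\gamma = x^{-1}\,T_b\,x\,T_b\,x^{-1}\,T_b^{-1} \ \in\Mcg^+ .
\end{equation}
\end{lemma}

\begin{proof}
Choose an embedded arc in $\Sigma^\circ$ from $\gamma$ to $a$, which avoids $b$ and meets $\gamma\cup a$ only at its endpoints. Let $\gamma'\subset\Sigma^\circ$ be the band sum of $\gamma$ and $a$ along this arc, and set
$$
x:=T_{\gamma'}\,T_\gamma^{-1}.
$$
The curves $\gamma$ and $\gamma'$ become isotopic when $a$ is capped with a disk. So $x$ belongs to $p(\pi)\cdot\langle T_a\rangle$ by (P1).

The curve $b$ is disjoint from $\gamma$, so that $xT_bx^{-1}=T_{\gamma'}T_bT_{\gamma'}^{-1}$. Besides, $b$ meets $\gamma'$ exactly once, so that we have the braid relation $T_bT_{\gamma'}T_b=T_{\gamma'}T_bT_{\gamma'}$. Therefore
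$$
T_b\,\big(xT_bx^{-1}\big)\,T_b^{-1}
=\big(T_bT_{\gamma'}T_b\big)\,T_{\gamma'}^{-1}T_b^{-1}=T_{\gamma'} .
$$
We conclude using $T_\gamma=x^{-1}T_{\gamma'}$.
\end{proof}

\begin{proposition}
\label{prop:generation}
The group $\Mcg^+$ is generated by $p(\pi)$, $T_a$ and $T_b$.
\end{proposition}

\begin{proof}
Since $\Mcg$ is generated by Dehn twists, the subgroup generated by these elements contains $\Mcg$ by Lemma~\ref{lem:formula}. It then contains the image of $\Mcg(\Sigma^\circ)$ by (P1), and Lemma~\ref{lem:Humphries} applies.
\end{proof}

We can now prove the statement from which the rest of the paper is derived.

\begin{theorem}
\label{th:general}
Let $\rho:\Mcg^+\to G$ be a surjective homomorphism onto any group, and let $n\geq 0$ be an integer such that $\rho(T_a)^n=1$. Let $N$ be the normal subgroup of $\pi$ consisting of the elements $u$ such that
\begin{itemize}
\item[(i)] $\rho(p(u))=1$,
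\item[(ii)] $p(u)$ acts trivially on $H^+/nH^+$,
\item[(iii)] the homology class of $u$ belongs to $nH$.
\end{itemize}
Then $\rho(\Mcg_N)$ is contained in the center of $G$.
\end{theorem}

\noindent
Note that $n=0$ is always allowed.

\begin{proof}
Let $f\in\Mcg_N$ and $u\in\pi$. According to (P2), there is an $m\in\Z$ such that
\begin{equation}
\label{eq:conjugation}
f\,p(u)\,f^{-1}=p(f(u))\,T_a^m .
\end{equation}
We first let both sides act on $H^+/nH^+$. Condition (iii) shows that $f$ acts trivially on $H/nH$, hence on $H^+/nH^+$. Condition (ii) shows that $p(f(u))$ and $p(u)$ act in the same way. So $T_a^m$ acts trivially. Since $T_a^m$ sends the class $b$ to $b\pm ma$, we get $m\in n\Z$, and therefore $\rho(T_a)^m=1$.

We now apply $\rho$ to (\ref{eq:conjugation}). Condition (i) gives $\rho(p(f(u)))=\rho(p(u))$, so that $\rho(f)$ commutes with $\rho(p(u))$. Moreover, $f$ commutes with $T_a$ and $T_b$, because it is supported in $\Sigma$. By Proposition~\ref{prop:generation}, $\rho(f)$ is central.
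\end{proof}

\subsection{A converse}

In the other direction, centrality forces a trivial action on the fundamental group.

\begin{lemma}
\label{lem:converse}
Let $K$ be a characteristic subgroup of $\pi^+$ and let $f\in\Mcg$. If $f$ centralizes the image of $\Mcg^+$ in $\Aut(\pi^+/K)$, then $f$ acts trivially on $\pi^+/K$.
\end{lemma}

\begin{proof}
Let $\alpha\in\pi^+$ be represented by a non-separating simple loop in the added torus, so that $f(\alpha)=\alpha$. For all $\varphi\in\Mcg^+$, we have
$$
f(\varphi(\alpha))\equiv\varphi(f(\alpha))=\varphi(\alpha) \mod K .
$$
The group $\pi^+$ is generated by non-separating simple loops. By the change of coordinates principle, each of them has the form $\varphi(\alpha)^{\pm 1}$.
\end{proof}

\section{Finite quotients and congruence subgroups}

In this section, we apply Theorem~\ref{th:general} to finite groups. For any surface $S$ with a base point on its boundary, $\hMcg(S)$ acts continuously on $\hpi_1(S)$, and we denote by $C(S)$ the kernel of this action. Thus $C=C(\Sigma)$ is the intersection of the closures of the congruence subgroups of $\Mcg$. Every finite-index subgroup of $\pi$ contains a characteristic one of finite index, so every congruence subgroup contains a normal congruence subgroup.

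\subsection{The congruence kernel}

We start with a description of congruence subgroups in which the fundamental group does not appear.

\begin{theorem}
\label{th:kernel}
A subgroup of $\Mcg$ is a congruence subgroup if, and only if, it contains
$$
Z_\rho:=\big\{f\in\Mcg \ \big\vert\ \rho(f)\hbox{ is central in }F\big\}
$$
for some surjection $\rho:\Mcg^+\to F$ onto a finite group. Consequently, $C$ is the inverse image of the center of $\hMcg^+$ by the natural map $\hMcg\to\hMcg^+$.
\end{theorem}

\begin{proof}
Given $\rho$, we apply Theorem~\ref{th:general} with $n$ the order of $\rho(T_a)$. The resulting subgroup $N$ has finite index in $\pi$, and $\Mcg_N\subset Z_\rho$. So $Z_\rho$ is a congruence subgroup.

Conversely, let $N$ be a finite-index normal subgroup of $\pi$. Choose a finite-index characteristic subgroup $K$ of $\pi^+$ inside the inverse image of $N$ by the retraction $\pi^+\to\pi$. Then $K\cap\pi\subset N$. Let $F$ be the image of $\Mcg^+$ in $\Aut(\pi^+/K)$ and let $\rho:\Mcg^+\to F$ be the projection. By Lemma~\ref{lem:converse}, we have $Z_\rho\subset\Mcg_N$.

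It follows that $C$ is the intersection of the closures of the subgroups $Z_\rho$. This intersection consists of the elements of $\hMcg$ that are central in every finite quotient of $\Mcg^+$.
\end{proof}

\begin{corollary}
The kernel of $\hMcg\to\hMcg^+$ contains $[C,\hMcg]$ and is contained in $C$. In particular, this map is injective if $C$ is trivial, and $C$ is central if this map is injective.
\end{corollary}

We will need Theorem~\ref{th:kernel} in the following form.

\begin{corollary}
\label{cor:subsurface}
Let $S\subset\Sigma$ be a subsurface with connected boundary, of genus $h$ with $1\leq h<g$. An element $z\in\hMcg(S)$ belongs to $C(S)$ if, and only if, its image in $\hMcg$ belongs to $C$. In that case, the image is central in $\hMcg$.
\end{corollary}

\begin{proof}
We can assume that $\Sigma$ is a boundary connected sum of $S$ with another surface. Then $\pi$ is the free product of $\pi_1(S)$ with a group on which $\Mcg(S)$ acts trivially, and $\hpi_1(S)$ is a retract of $\hpi$. This gives the first assertion. For the same reason, $C(S)$ is sent into $C(S')$, where $S'$ is a subsurface of genus $g-1$ such that $S\subset S'$ and $(S')^+=\Sigma$. We conclude by applying Theorem~\ref{th:kernel} to $S'$.
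\end{proof}

\subsection{Reducible elements}

We now pass from subsurfaces with connected boundary to stabilizers of arbitrary curves. The next lemma is a version of the known fact that punctures do not affect the congruence kernel \cite{Asada,Boggi_hyperelliptic}. We use the notation of \S\ref{subsec:Birman}, and we extend $p$ to profinite completions by continuity.

\begin{lemma}
\label{lem:hole}
Every element of $C(S^\circ)$ is the product of $T_c^m$, for some $m\in\widehat{\Z}$, with the image of an element of $C(S)$.
\end{lemma}

\begin{proof}
By (P1) and compactness, any $z\in\hMcg(S^\circ)$ can be written as $z=p(u)\,T_c^m f$ with $u\in\hpi_1(S)$, $m\in\widehat{\Z}$ and $f\in\hMcg(S)$. Assume that $z\in C(S^\circ)$. The twist $T_c$ acts trivially on $\pi_1(S^\circ)$, and $p(u)$ acts trivially on the quotient $\hpi_1(S)$ of $\hpi_1(S^\circ)$ by (P3). Hence $f\in C(S)$. Since $z$, $T_c$ and $f$ fix the generator $c$, so does $p(u)$.

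Let $P$ be a finite quotient of $\pi_1(S)$, and let $(e_y)_{y\in P}$ be the canonical basis of $\mathbb{F}_2[P]$. Consider the homomorphism
$$
\psi:\pi_1(S^\circ)=\pi_1(S)*\langle c\rangle\longrightarrow \mathbb{F}_2[P]\rtimes P
$$
which extends $\pi_1(S)\to P$ and sends $c$ to $e_1$. By (P3), for all $v\in\pi_1(S)$ we have $\psi\big(p(v)(c)\big)=e_{y}$, where $y$ is the image of $v^{-1}$ in $P$. By continuity, the same is true for all $v\in\hpi_1(S)$. Taking $v=u$, we see that $u$ is trivial in $P$. Since $P$ is arbitrary, $u=1$.
\end{proof}

A curve in $\Sigma$ is \emph{essential} if it neither bounds a disk nor is parallel to the boundary. A mapping class is \emph{reducible} if it preserves, up to isotopy, a non-empty system of disjoint essential curves.

\begin{theorem}
\label{th:reducible}
Assume that $g\geq 2$.
\begin{itemize}
\item[(1)] For any essential curve $\gamma$, the intersection of $C$ with the closure of $\Stab(\gamma)$ is central in $\hMcg$.
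\item[(2)] For any surjection $\rho:\Mcg\to F$ onto a finite group, there is a congruence subgroup $\Gamma$ such that $\rho$ sends every reducible element of $\Gamma$ to the center of $F$.
\end{itemize}
\end{theorem}

\begin{proof}
We will use the following consequence of M.~Hall's theorem \cite{Hall}: the profinite completion of a finitely generated subgroup of $\pi$ embeds into $\hpi$. Let $z\in C$ belong to the closure of $\Stab(\gamma)$.

Assume first that $\gamma$ is non-separating, and let $R$ be the complement of an open annular neighborhood of $\gamma$. Since $z$ acts trivially on $H/3H$, it lies in the closure of the subgroup that preserves the orientation of $\gamma$. So $z$ is the image of some $z'\in\hMcg(R)$. As $\hpi_1(R)$ embeds into $\hpi$, we have $z'\in C(R)$. Now $R=(S^\circ)^\circ$, where $S$ has genus $g-1$ and connected boundary, and both holes are isotopic to $\gamma$ in $\Sigma$. Using Lemma~\ref{lem:hole} twice, we get
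$$
z=T_\gamma^m\, z_0
$$
where $m\in\widehat{\Z}$ and $z_0$ comes from $C(S)$. By Corollary~\ref{cor:subsurface}, $z_0$ is central and belongs to $C$. Hence $T_\gamma^m\in C$, and the action on $H\otimes\widehat{\Z}$ shows that $m=0$. So $z=z_0$ is central.

Assume next that $\gamma$ is separating. It cuts $\Sigma$ into a surface $S_1$ with boundary $\gamma$, and a surface $S_2^\circ$ which contains $\partial\Sigma$ and whose hole is $\gamma$. Both $S_1$ and $S_2$ have connected boundary and genus between $1$ and $g-1$. We can write $z=z_1z_2$, where $z_1$ comes from $\hMcg(S_1)$ and $z_2$ is the image of some $z_2'\in\hMcg(S_2^\circ)$. The element $z_1$ acts trivially on the subgroup $\hpi_1(S_2^\circ)$ of $\hpi$, so that $z_2'\in C(S_2^\circ)$. We apply Lemma~\ref{lem:hole} and move the resulting power of $T_\gamma$ into $z_1$. Thus we can assume that $z_2$ comes from $C(S_2)$. By Corollary~\ref{cor:subsurface}, $z_2$ is central and belongs to $C$. Then $z_1\in C$, and $z_1$ is central by the same corollary. This proves (1).

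To prove (2), extend $\rho$ to $\hMcg$, and let $\gamma_1,\dots,\gamma_r$ represent the finitely many $\Mcg$-orbits of essential curves. The set
$$
X:=\bigcup_{i=1}^r\Big\{z\in\overline{\Stab(\gamma_i)}\ \Big\vert\ \rho(z)\hbox{ is not central in }F\Big\}
$$
is compact, and it is disjoint from $C$ by (1). Hence it is disjoint from the closure of some congruence subgroup $\Gamma$. We can take $\Gamma$ to be normal and to act trivially on $H/3H$. By a theorem of Ivanov \cite[Chapter 1]{Ivanov_book}, a mapping class that acts trivially on $H/3H$ and preserves a system of disjoint essential curves fixes each of these curves. So any reducible element of $\Gamma$ is conjugate to an element of $\Gamma\cap\Stab(\gamma_i)$ for some $i$. This element is not in $X$, so that its image in $F$ is central.
\end{proof}

\begin{remark}
If $F$ has trivial center, for instance if it is a non-abelian simple group, then the kernel of $\rho$ contains all the reducible elements of a congruence subgroup.
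\end{remark}

\subsection{Example: quantum representations}

The ambiguity due to the center disappears for projective representations that are compatible with connected sums. Let $\Sigma\natural\Sigma$ be the boundary connected sum of two copies of $\Sigma$, and let $i_1,i_2:\Mcg\to\Mcg(\Sigma\natural\Sigma)$ be the two inclusions.

\begin{proposition}
\label{prop:tensor}
Let $V$ and $W$ be non-zero finite-dimensional vector spaces over a non-archimedean local field, and consider homomorphisms
$$
\rho:\Mcg\to\PGL(V)
\quad\hbox{and}\quad
\sigma:\Mcg(\Sigma\natural\Sigma)\to\PGL(W).
$$
Assume that the image of $\sigma$ is relatively compact. Assume also that $W$ contains a copy of $V\otimes V$ which is preserved by $\sigma\big(i_1(f_1)\,i_2(f_2)\big)$, and on which this element acts as $\rho(f_1)\otimes\rho(f_2)$, for all $f_1,f_2\in\Mcg$. Then the inverse image by $\rho$ of any open subgroup of $\PGL(V)$ is a congruence subgroup.
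\end{proposition}

\begin{proof}
Compact subgroups of $\PGL(W)$ are profinite, so $\sigma$ extends continuously to $\hMcg(\Sigma\natural\Sigma)$. The natural map
$$
\PGL(V)\times\PGL(V)\longrightarrow\PGL(V\otimes V)
$$
is a closed embedding. Hence $\rho$ extends continuously to $\hMcg$, and the relation between $\rho$ and $\sigma$ still holds for $f_1,f_2\in\hMcg$.

Let $z\in C$. By Corollary~\ref{cor:subsurface}, $i_1(z)$ is central in $\hMcg(\Sigma\natural\Sigma)$. Since $i_1$ and $i_2$ are conjugate, we get $i_1(z)=i_2(z)$. So $\rho(z)\otimes 1=1\otimes\rho(z)$ in $\PGL(V\otimes V)$, which forces $\rho(z)=1$. Thus the inverse image in $\hMcg$ of an open subgroup is an open subgroup containing $C$. By compactness, it contains the closure of a congruence subgroup.
\end{proof}

Let $r\geq 5$ be a prime. The $\SO(3)$ topological quantum field theory at level $r$ associates to a closed surface a projective representation of its mapping class group over a cyclotomic field \cite{BHMV}. This representation preserves a lattice over the ring of integers $\mathcal{O}$ of that field \cite{GM}. We denote by $L$ the lattice associated to $\Sigma$ capped with a disk.

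\begin{corollary}
For any non-zero ideal $\mathfrak{a}$ of $\mathcal{O}$, the elements of $\Mcg$ that act on $L/\mathfrak{a}L$ by scalars form a congruence subgroup.
\end{corollary}

\begin{proof}
We can assume that $\mathfrak{a}$ is a power of a prime ideal $\mathfrak{p}$. Let $V$ and $W$ be the spaces associated to the capped surfaces $\Sigma$ and $\Sigma\natural\Sigma$, with scalars extended to the $\mathfrak{p}$-adic completion of the field. The invariant lattice makes the image of $\sigma$ relatively compact. By the splitting theorem of \cite{BHMV}, $V\otimes V$ is the summand of $W$ in which the separating curve has the trivial color. So Proposition~\ref{prop:tensor} applies.
\end{proof}

\noindent
In particular, the finite simple quotients that Masbaum--Reid \cite{MR} and Funar \cite{Funar} extracted from these representations are congruence quotients of $\Mcg$.

\section{Nilpotent quotients and the Johnson filtration}

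In this section, we apply Theorem~\ref{th:general} to the groups $\Mcg^+/\Gamma_k\Torelli^+$. We then interpret the result in terms of surgery on $3$-manifolds.

\subsection{Comparison of the two filtrations}

We first need to locate the lower central series of $p(\pi)$ in that of the Torelli group.

\begin{lemma}
\label{lem:depth}
If $g\geq 2$, then $p(\Gamma_{20k}\pi)\subset\Gamma_k\Torelli^+$ for all $k\geq 1$.
\end{lemma}

\begin{proof}
The surface $\Sigma^+$ has genus at least $3$. By Johnson's theorem \cite{Johnson}, the abelianization of $\Torelli^+$ has an $\Mcg^+$-invariant filtration with successive quotients
$$
\Lambda^3H^+,\qquad \Lambda^2H^+\otimes\Z/2,\qquad H^+\otimes\Z/2,\qquad \Z/2 .
$$
Complete a basis of $H$ with $a$ and $b$. Give the weight $1$ to $a$, the weight $-1$ to $b$, and the weight $0$ to the other basis vectors. Then every monomial of $\Lambda^iH^+$ has weight $-1$, $0$ or $1$. By Lemma~\ref{lem:flag}, $p(u)-1$ sends a monomial to a combination of monomials of strictly larger weight. Therefore the abelianization of $\Torelli^+$ has a filtration of length $3+3+3+1=10$, on the quotients of which $p(\pi)$ acts trivially.

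Set $G:=p(\pi)\cdot\Torelli^+$. With the notation of the Appendix, we have shown that $[\Torelli^+,{}_{10}\,G]\subset[\Torelli^+,\Torelli^+]$. Besides, $\Gamma_3G\subset\Torelli^+$ by Lemma~\ref{lem:flag}. Lemma~\ref{lem:commutators} now gives
$$
\Gamma_{3+19(k-1)}\,G\ \subset\ [\Torelli^+,{}_{19(k-1)}\,G]\ \subset\ \Gamma_k\Torelli^+,
$$
and we have $3+19(k-1)\leq 20k$.
\end{proof}

\begin{theorem}
\label{th:Johnson}
Assume that $g\geq 2$. For all $k\geq 1$, we have
$$
\Mcg[20k]\ \subset\ \big\{f\in\Mcg\ \big\vert\ f\hbox{ is central in }\Mcg^+/\Gamma_k\Torelli^+\big\}\ \subset\ \Mcg[k].
$$
\end{theorem}

\begin{proof}
We apply Theorem~\ref{th:general} to the projection $\rho:\Mcg^+\to\Mcg^+/\Gamma_k\Torelli^+$, with $n=0$. By Lemma~\ref{lem:depth}, the elements of $\Gamma_{20k}\pi$ satisfy conditions (i) and (ii), and they clearly satisfy (iii). So $\Gamma_{20k}\pi\subset N$ and $\Mcg[20k]\subset\Mcg_N$. This proves the first inclusion.

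The group $\Gamma_k\Torelli^+$ acts trivially on $\pi^+/\Gamma_{k+1}\pi^+$. So, by Lemma~\ref{lem:converse}, an element of $\Mcg$ that is central modulo $\Gamma_k\Torelli^+$ acts trivially on $\pi^+/\Gamma_{k+1}\pi^+$. Since $\pi$ is a retract of $\pi^+$, it belongs to $\Mcg[k]$.
\end{proof}

In large genus, the additional handle can be found inside $\Sigma$. This gives an integral counterpart to the centrality theorem of \cite{KRW}.

\begin{corollary}
\label{cor:stable}
For every $k\geq 1$, there is an integer $g_k$ such that $\big[\Mcg[20k],\Mcg\big]\subset\Gamma_k\Torelli$ for all $g\geq g_k$.
\end{corollary}

\begin{proof}
Church and Putman proved that, for every $l$, there is an integer $G_l$ with the following property: in any genus, $\Mcg[l]$ is generated by elements supported on subsurfaces with connected boundary and of genus at most $G_l$ \cite{CP}. Take $l:=20k$ and $g_k:=\max(G_l+1,3)$. Write $\Sigma=S^+$, where $S$ has genus $g-1$. Each of these generators is conjugate to an element of $\Mcg(S)\cap\Mcg[l]$. This intersection is $\Mcg(S)[l]$, because $\pi_1(S)$ is a retract of $\pi$. So each generator is central modulo $\Gamma_k\Torelli$, by Theorem~\ref{th:Johnson} applied to $S$.
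\end{proof}

We also get information on the Johnson homomorphisms $\tau_k$ outside any stable range. Let $\Gr\Torelli$ be the graded Lie ring of the lower central series of $\Torelli$. The restriction of $\tau_k$ to $\Gamma_k\Torelli$ factors through $\Gr_k\Torelli$.

\begin{corollary}
\label{cor:graded}
Assume that $g\geq 3$. For all $k\geq 1$, the kernel of $\tau_k\otimes\Q$ on $\Gr_k\Torelli\otimes\Q$ is sent to elements of the Lie algebra $\Gr\Torelli^+\otimes\Q$ that are central and $\Sp(H^+)$-invariant.
\end{corollary}

\begin{proof}
We use Hain's theorem that $\tau_j(\Gamma_j\Torelli)$ has finite index in $\tau_j(\Mcg[j])$ for all $j$ \cite{Hain}. Let $\kappa\in\Gr_k\Torelli$ be such that $\tau_k(\kappa)=0$. We claim that, for every $j>k$, some non-zero multiple of $\kappa$ is represented by an element $f$ of $\Gamma_k\Torelli\cap\Mcg[j]$. This is clear for $j=k+1$. If it holds for $j$, we can find $m\geq 1$ and $h\in\Gamma_j\Torelli$ such that $\tau_j(f^m)=\tau_j(h)$. Then $f^mh^{-1}$ belongs to $\Gamma_k\Torelli\cap\Mcg[j+1]$ and has the same class as $f^m$ in $\Gr_k\Torelli$. This proves the claim.

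Take $j:=20(k+2)$. By Theorem~\ref{th:Johnson}, $f$ is central in $\Mcg^+/\Gamma_{k+2}\Torelli^+$. So its class in $\Gr_k\Torelli^+$ is invariant under $\Mcg^+$, and it commutes with $\Gr_1\Torelli^+$, which generates $\Gr\Torelli^+$.
\end{proof}

\begin{remark}
``Central'' cannot be replaced by ``trivial'' in Theorem~\ref{th:Johnson}. For $g\geq 3$, the kernel of $\tau_2$ on $\Gr_2\Torelli$ contains a class on which the core of the Casson invariant is not zero \cite{Hain,Morita_survey}. This invariant is compatible with the addition of handles and vanishes on $\Gamma_3\Torelli^+$. By the claim in the previous proof, no term $\Mcg[j]$ is contained in $\Gamma_3\Torelli^+$.
\end{remark}

\subsection{Topological interpretation}

Let $M$ be a compact connected oriented $3$-manifold. Given an embedding of $\Sigma$ in the interior of $M$ and an $f\in\Torelli$, we denote by $M_f$ the result of cutting $M$ along $\Sigma$ and gluing back with $f$. The \emph{$Y_k$-equivalence} is the equivalence relation generated by such twists with $f\in\Gamma_k\Torelli$, for surfaces of any genus. The \emph{$J_k$-equivalence} is defined in the same way with $f\in\Mcg[k]$. The first relation governs the finite-type invariants of Goussarov and Habiro: invariants of degree less than $k$, with values in any abelian group, are constant on $Y_k$-equivalence classes \cite{Habiro}. The two relations were compared in low degrees by Massuyeau and Meilhan \cite{MM}. Here is a comparison in all degrees.

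\begin{theorem}
\label{th:surgery}
Fix any embeddings of $\Sigma$ in $M$ and in $S^3$. For all $f\in\Mcg[20k]$, the manifold $M_f$ is $Y_k$-equivalent to the connected sum $M\,\sharp\, S^3_f$.
\end{theorem}

\begin{proof}
Choose a ball in $M$ disjoint from $\Sigma$, and place in it a copy $\Sigma'$ of the embedding $\Sigma\subset S^3$. Join $\Sigma$ to $\Sigma'$ by a band which respects the orientations, and add a trivial handle. We get a surface $R\subset M$ with connected boundary and of genus $2g+1\geq 3$. Let $f'$ be the copy of $f$ on $\Sigma'$. Twisting $M$ along $R$ by $f$ gives $M_f$, and twisting by $f'$ gives $M\,\sharp\,S^3_f$.

The element $f$ belongs to $\Mcg(\Sigma\natural\Sigma')[20k]$, and $R=(\Sigma\natural\Sigma')^+$. By Theorem~\ref{th:Johnson}, $f$ is central in $\Mcg(R)$ modulo $\Gamma_k\Torelli(R)$. Since $f'$ is conjugate to $f$ in $\Mcg(R)$, it follows that $f'f^{-1}\in\Gamma_k\Torelli(R)$. So the two manifolds differ by a twist with an element of $\Gamma_k\Torelli(R)$, along a parallel copy of $R$.
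\end{proof}

\noindent
Thus the $Y_k$-equivalence class of $M_f$ does not depend on the way $\Sigma$ is embedded in $M$. Applying Theorem~\ref{th:surgery} to each move in a sequence of twists, we obtain the following.

\begin{corollary}
If $M'$ is $J_{20k}$-equivalent to $M$, then $M'$ is $Y_k$-equivalent to the connected sum of $M$ with an integral homology $3$-sphere.
\end{corollary}

\appendix

\section{Review of a commutator estimate}

Let $I$ be a normal subgroup of a group $G$. We set $[I,{}_0\,G]:=I$ and $[I,{}_{j+1}\,G]:=\big[[I,{}_j\,G],G\big]$. The following lemma is a form of Stewart's refinement \cite{Stewart} of P.~Hall's nilpotency criterion. We include its proof for completeness.

\begin{lemma}
\label{lem:commutators}
Assume that $[I,{}_d\,G]\subset[I,I]$ for some $d\geq 1$. Then, for all $k\geq 1$,
$$
[I,{}_{(2d-1)(k-1)}\,G]\subset\Gamma_kI .
$$
\end{lemma}

\begin{proof}
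For $0\leq j<d$, give the normal subgroup $I_j:=[I,{}_j\,G]$ the weight $d+j$. Call a \emph{bracket} any formal iterated commutator of one or more of the $I_j$, with an arbitrary arrangement of parentheses. Its weight is the sum of the weights of its entries, and it defines a normal subgroup of $G$. Let $E_m$ be the product of the subgroups defined by the brackets of weight at least $m$.

We show, by induction on the number of entries, that a bracket $X$ of weight $w$ satisfies $[X,G]\subset E_{w+1}$. If $X=I_j$ with $j<d-1$, then $[X,G]=I_{j+1}$. If $X=I_{d-1}$, then $w=2d-1$ and $[X,G]$ is contained in $[I_0,I_0]$, whose weight is $2d$. Finally, if $X=[X_1,X_2]$, the three subgroups lemma gives
$$
[X,G]\subset\big[[X_1,G],X_2\big]\cdot\big[X_1,[X_2,G]\big],
$$
and the induction hypothesis applies.

Thus $[E_m,G]\subset E_{m+1}$ for all $m$. Since $I\subset E_d$, we get $[I,{}_j\,G]\subset E_{d+j}$ for all $j\geq 0$. Each entry of a bracket has weight at most $2d-1$. So a bracket of weight greater than $(2d-1)(k-1)$ has at least $k$ entries, and it is contained in $\Gamma_kI$.
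\end{proof}

\end{document}
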